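\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=2.2cm,a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{\textbf{Remark}}
\numberwithin{equation}{section}
\numberwithin{thm}{section}
\allowdisplaybreaks

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Var}{\mathrm{Var}}
\DeclareMathOperator*{\avg}{avg}

\title[Gaussian structure of eigenfunctions]{Gaussian structure of eigenfunctions on surfaces}
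\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J50, 58J51, 35P20, 60G60, 37A30}
\keywords{Berry's conjecture, random waves, small-scale equidistribution, local weak limits, joinings}

\begin{document}

\begin{abstract}
We describe what a high energy Laplace eigenfunction on a surface can look like near a typical point. For every metric and every sequence of eigenfunctions, each ergodic component of a local weak limit is a sum of plane waves plus an independent Gaussian field. For quantum ergodic sequences we deduce that Berry's random wave conjecture is equivalent to equidistribution of $L^2$ mass down to the Planck scale, and that it holds whenever the fourth moment tends to $3$. Both results come from a classification of the ergodic stationary solutions of the planar Helmholtz equation with finite variance, with no assumption on the spectral measure.
\end{abstract}

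\maketitle

By a \emph{stationary wave} we mean a random real solution $u$ of
$$\Delta u+u=0\quad\text{on }\R^2$$
whose law is translation invariant and for which $\E[u(0)^2]<\infty$. Its covariance is the Fourier transform of a measure on $\S^1$, the spectral measure. The basic example is Berry's random wave, the centred Gaussian field whose spectral measure is normalised arc length. Berry \cite{Ber77} proposed it as the local model for eigenfunctions of chaotic systems.

Much is known about the small-scale structure of this model. Tacy \cite{Tacy} showed that the mass of a Gaussian random wave equidistributes along all line segments, while it has logarithmic concentrations at Planck scale in phase space. She related these concentrations to the filaments seen in simulations. Gass--Peccati--Stecconi \cite{GPS} showed that its large-scale fluctuations match those of a Poisson line process. In such results Gaussian coefficients are an assumption. In this paper we ask how much of that assumption is forced on an actual eigenfunction.

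Let $M$ be a compact Riemannian surface or a bounded planar domain, with area measure $dp$ normalised to have mass one. Let $\phi_j$ be real functions with
$$\Delta\phi_j+\lambda_j^2\phi_j=0,\qquad\int_M\phi_j^2\,dp=1,\qquad\lambda_j\to\infty.$$
Boundary conditions play no role. Fix an orthonormal frame that is smooth off a closed null set, choose $p\in M$ at random, and set
$$\phi_{j,p}(x)=\phi_j(\exp_p(x/\lambda_j)),\qquad x\in\R^2.$$
A \emph{local weak limit} is a subsequential limit in law of $\phi_{j,p}$, for locally uniform convergence. Such limits always exist. In the formulation of Ingremeau \cite{Ing} and Abert--Bergeron--Le Masson \cite{ABL}, Berry's conjecture says that in chaotic settings the only one is Berry's random wave.

Bourgain \cite{Bou14} and Buckley--Wigman \cite{BW16} used the arithmetic of lattice points to obtain Gaussian limits for certain eigenfunctions on the torus (see \cite{Ing}). Our first result needs no hypothesis on the metric, the geodesic flow or the sequence.

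\begin{thm}\label{thm:eigen}
Almost every ergodic component of any local weak limit of $(\phi_j)$ has the form
\begin{equation}\label{form}
u(x)=\sum_k a_k\cos(\langle x,\xi_k\rangle+\alpha_k)+u_c(x).
\end{equation}
Here the $\xi_k\in\S^1$ and the $a_k\geq0$ are deterministic, $\sum a_k^2<\infty$, and the phases $\alpha_k$ are random. The field $u_c$ is a centred Gaussian stationary wave, independent of the phases, whose spectral measure has no atoms.
\end{thm}

The data $\xi_k$, $a_k$ and the spectral measure of $u_c$ may vary from one component to another. Flat tori show that the plane waves cannot be omitted.

Recall that $(\phi_j)$ is \emph{quantum ergodic} if $\langle Op(a)\phi_j,\phi_j\rangle$ tends to the Liouville average of $a$ for every symbol $a$ compactly supported over the interior of $M$. When the flow is ergodic this holds along a density one subsequence of any eigenbasis. Three predictions of the random wave model have been studied as separate conjectures: Gaussian value distribution \cite{HR92}, a Gaussian fourth moment, and equidistribution in almost every ball down to the Planck scale (see \cite{Hum18} for the last two). We show that each of them implies Berry's conjecture in full.

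\begin{thm}\label{thm:berry}
For a quantum ergodic sequence $(\phi_j)$ the following are equivalent.
\begin{enumerate}[(i)]
\item $\phi_{j,p}$ converges in law to Berry's random wave.
\item Whenever $r_j\to0$ and $\lambda_jr_j\to\infty$, the function $p\mapsto\avg_{B(p,r_j)}\phi_j^2$ tends to $1$ in $L^1$ on compact subsets of the interior of $M$.
\item $\phi_j(p)$ converges in law to a standard Gaussian variable.
\end{enumerate}
All three hold if
\begin{equation}\label{fourth}
\limsup_{j\to\infty}\int_M\phi_j^4\,dp\leq3.
\end{equation}
\end{thm}

\begin{rmk}
We do not prove that any of these conditions holds on a given chaotic surface. In negative curvature, equidistribution is known at logarithmic scales \cite{Han15,HR16}. Theorem \ref{thm:berry} says that, for a quantum ergodic sequence, reaching the Planck scale is the only thing that separates it from Berry's conjecture.
\end{rmk}

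Both theorems rest on the following classification.

\begin{thm}\label{thm:class}
Every ergodic stationary wave has the form \eqref{form}.
\end{thm}

Thus ergodicity and the covariance $J_0(|x|)$ already determine Berry's random wave, filaments included. Theorem \ref{thm:eigen} needs the full statement, singular continuous spectrum included, since we have no control on the spectral measures of the components.

The closest earlier results are in ergodic theory. Foia\c{s}--Str\u{a}til\u{a} \cite{FS68} proved that an ergodic process is Gaussian if its spectral measure is continuous and carried by a symmetrised Kronecker set. Parreau \cite{Par} extended this to independent Helson sets and to actions of locally compact abelian groups. Such sets are free of additive relations, whereas the circle has many. Backhausz--Szegedy \cite{BS19} proved Gaussianity for the eigenvector processes on trees that arise from random regular graphs, using entropy inequalities that come from the randomness of the graph.

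\begin{rmk}
Curvature of the circle is not enough for Theorem \ref{thm:class}. Limits of quadratic Weyl sums give ergodic fields with continuous spectrum on a parabola, and their value distribution is not Gaussian \cite{Mar99}. The property that distinguishes the circle is Lemma \ref{lem:rot}. Our argument is specific to dimension two.
\end{rmk}

The proof of Theorem \ref{thm:class} is by contradiction. In Section \ref{sec:wick} we show that fourth moments are always Gaussian, so that multiplication by a bounded function of mean zero acts compactly on waves. This makes a non-Gaussian wave rigid: its symmetries form a Lie group, and any coupling of two copies that keeps them close comes from a symmetry (Section \ref{sec:sym}). Two realisations that are close on a large box must then differ by a slowly varying symmetry, and the geometry of the circle leaves very few of these. As a result there are very few different large patches, which is incompatible with continuous spectrum (Section \ref{sec:count}). Studying joinings through the slow separation of nearby orbits is an idea of Ratner \cite{Rat83}. Section \ref{sec:eigen} contains the applications to eigenfunctions, and two technical lemmata are deferred to Section \ref{sec:tech}.

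\section{Fourth moments}\label{sec:wick}

In this section we compute fourth moments in an arbitrary ergodic system. A \emph{system} is a measure preserving action $\omega\mapsto\omega\cdot x$ of $\R^2$ on a standard probability space $(X,\mu)$. For $f\in L^2(X)$ put $T_xf(\omega)=f(\omega\cdot x)$ and define $\sigma_f$ by $\langle T_xf,f\rangle=\int e^{i\langle x,\xi\rangle}d\sigma_f$. We write $f_I$ for the spectral projection of $f$ to a set $I$, and $\norm{\cdot}$ for the $L^2$ norm. Let
$$W=W(X)=\{f\in L^2(X):\sigma_f\text{ is carried by }\S^1\text{ and has no atoms}\},$$
and let $P$ be the orthogonal projection onto $W$. Since $Pf$ is a spectral projection of $f$, it does not change when $X$ is replaced by an extension.

\begin{lemma}\label{lem:wick}
If the system is ergodic then $W\subset L^4$, and for $f_1,\dots,f_4\in W$,
\begin{equation}\label{wick}
\E[f_1f_2f_3f_4]=\E[f_1f_2]\E[f_3f_4]+\E[f_1f_3]\E[f_2f_4]+\E[f_1f_4]\E[f_2f_3].
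\end{equation}
\end{lemma}

\begin{proof}
We first show that $\norm{f}_4\leq C\norm f$, by the usual $L^4$ argument for the circle \cite{Cor82}. We may assume that $f$ has spectrum in a short arc. Let $I,J$ be subarcs of length $s$ whose distance lies between $s$ and $3s$, and rotate so that $(1,0)\in I$. Take a Schwartz function $\chi\neq0$ with Fourier support in the unit disc and put
$$F_I(x)=\chi\left(\frac{x_1}R,\frac{x_2}{sR}\right)f_I(\omega\cdot x).$$
Define $F_J$ in the same way. For large $R$ the Fourier transforms of $F_I$ and $F_J$ lie within $C/R$ of two slightly longer arcs, whose tangents make angles comparable to $s$. One of these neighbourhoods meets any translate of the other in area at most $C/(sR^2)$. By Plancherel and Cauchy--Schwarz,
$$\int|F_I\overline{F_J}|^2\leq\frac C{sR^2}\int|F_I|^2\int|F_J|^2.$$
Divide by $sR^2$ and let $R\to\infty$. The ergodic theorem, applied on the left to truncations of $|f_If_J|^2$, gives $\norm{f_I\overline{f_J}}\leq C\norm{f_I}\norm{f_J}$.

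Let $O_n$ be the sum of $f_I\overline{f_J}$ over all pairs of dyadic arcs of equal length at least $2^{-n}$ which are not adjacent but have adjacent parents. The sets $I-J$ have bounded overlap, so $\norm{O_n}\leq C\norm f^2$. The function $|f|^2-O_n$ has spectrum in a disc of radius $C2^{-n}$. Let $A_n$ be the convolution whose multiplier is a fixed smooth cut-off, dilated so that it equals one on this disc. Then $|f|^2-A_n|f|^2=O_n-A_nO_n$ has $L^2$ norm at most $C\norm f^2$. By the ergodic theorem $A_n|f|^2\to\norm f^2$ in $L^1$. Fatou's lemma gives the $L^4$ bound.

Now divide $\S^1$ into an even number of equal arcs and expand the left side of \eqref{wick}. As there are no atoms, we may approximate each piece by one whose spectrum avoids the endpoints. Four unit vectors with sum zero form two antipodal pairs. So only terms whose arcs are $I,-I,J,-J$ in some order survive. By the $L^4$ bound, the total of the terms with $J=\pm I$ tends to zero as the partition is refined. If $J\neq\pm I$, the products of the two pairs have spectra in $I-I$ and $J-J$, which meet only at the origin. By ergodicity the expectation then factorises. Summing gives \eqref{wick}.
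\end{proof}

By \eqref{wick} the map $f\otimes g\mapsto fg-\E[fg]$ has norm at most $\sqrt2$ from the Hilbert space $W\otimes W$ to $L^2$. This has two consequences. For bounded $V$, the operator $K_Vz=P((V-\E V)z)$ on $W$ is Hilbert--Schmidt, with
\begin{equation}\label{HS}
\norm{K_V}_{HS}\leq\sqrt2\norm V.
\end{equation}
For $f,g\in W$ and $\chi\in L^1(\R^2)$,
\begin{equation}\label{var}
\Var\left[\int\chi(x)T_x(f\overline g)\,dx\right]\leq2\iint|\widehat\chi(\xi'-\xi)|^2d\sigma_f(\xi)d\sigma_g(\xi').
\end{equation}

\section{Eigenfunctions and small-scale equidistribution}\label{sec:eigen}

In this section we assume Theorem \ref{thm:class} and prove the other two theorems.

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
We recall the standard facts about local weak limits \cite{Ing,ABL}. Interior elliptic estimates and Markov's inequality make the laws of $\phi_{j,p}$ tight in $C^\infty_{loc}$. Any limit $u$ solves $\Delta u+u=0$, and $\E[u(0)^2]\leq1$ by Fatou's lemma. A fixed translation in $x$ amounts, up to $o(1)$, to moving $p$ by a map that tends to the identity in $C^1_{loc}$. So $u$ is stationary, even conditionally on $p$. Almost every ergodic component is then an ergodic stationary wave, and Theorem \ref{thm:class} applies.
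\end{proof}

Let $u$ be a local weak limit and let $\sigma$ be the spectral measure of its ergodic component. This is a random measure, symmetric under $\xi\mapsto-\xi$. Identifying $\R^2$ with $\mathbb C$, put
$$c_n=\int_{\S^1}\overline\xi^{\,2n}d\sigma(\xi),\qquad n\geq0.$$
The next lemma says that the local distribution of directions can fluctuate only if the local mass $c_0$ does. It uses the fibrewise Fourier decomposition of the transport equation, as in \cite{GK80}.

\begin{lemma}\label{lem:ladder}
Suppose that $(\phi_j)$ is quantum ergodic, and that either (ii) holds or the functions $\phi_j^2$ are uniformly integrable. Then $\E|c_n|^2\leq\E(c_0-1)^2$ for $n\geq1$. Under (ii) we have $c_0=1$.
\end{lemma}

\begin{proof}
Work in an isothermal chart with metric $e^{2\psi}|dz|^2$, and put $a=\lambda_je^\psi/2$. Then $\partial\overline\partial\phi_j=-a^2\phi_j$. The functions $F_n=a^{-n}\partial^n\phi_j$ are bounded in $L^2_{loc}$, and
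$$\partial F_{n-1}=aF_n+O_{L^2}(1),\qquad\overline\partial F_n=-aF_{n-1}+O_{L^2}(1).$$
Hence
\begin{equation}\label{ladder}
\overline\partial(F_n^2)+\partial(F_{n-1}^2)\quad\text{is bounded in }L^1_{loc}.
\end{equation}
Let $q_n$ be the mollification of $F_n^2$ at scale $R_j/\lambda_j$. In the coordinate frame the local limit of $F_n$ is $(2\partial)^nu$, and the spatial mean of its square is $c_n$. A change of frame does not affect $|c_n|$. So, passing to a subsequence and letting $R_j\to\infty$ slowly, we may assume that $(p,q_0,|q_n|)$ converges in law to $(p,c_0,|c_n|)$. Under (ii), applied with $r_j=\sqrt{R_j}/\lambda_j$, we have $q_0\to1$ in $L^1_{loc}$ and so $c_0=1$. Under either hypothesis $q_0$ is locally uniformly integrable.

Put $\tilde q_0=q_0-1$, and $\tilde q_n=q_n$ for $n\geq1$. By quantum ergodicity all of these tend to zero as distributions. Fix a smooth cut-off $\chi$ in the chart. By \eqref{ladder} the functions $e_n=\overline\partial(\chi\tilde q_n)+\partial(\chi\tilde q_{n-1})$ are bounded in $L^1$, and they also tend to zero as distributions. With the Beurling transform $S=\partial\overline\partial^{-1}$,
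$$\chi q_n=(-S)^n(\chi\tilde q_0)+\sum_{k=1}^n(-S)^{n-k}\overline\partial^{-1}e_k.$$
The operators in the sum have kernels homogeneous of degree $-1$, so the sum tends to zero in $L^1_{loc}$. Write
$$\tilde q_0=(\min(q_0,L)-1)+(q_0-L)_+.$$
The last term is small in $L^1_{loc}$ for large $L$, uniformly in $j$. Since $S^n$ is of weak type $(1,1)$, its contribution is small in measure. Since $S^n$ is unitary on $L^2$, letting $j$ and then $L$ tend to infinity gives
$$\E\left[\chi^2e^{-2\psi}|c_n|^2\right]\leq\E\left[\chi^2e^{-2\psi}(c_0-1)^2\right].$$
A partition of unity finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:berry}]
Clearly (i) implies (iii). Berry's random wave is ergodic. So (i) shows that the negative part of $\avg_{B(p,R/\lambda_j)}\phi_j^2-1$ tends to zero in $L^1_{loc}$ as $j$ and then $R$ tend to infinity. By quantum ergodicity so does the positive part. Averaging over larger balls gives (ii).

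For the converse statements let $u$ be any local weak limit. In each case Lemma \ref{lem:ladder} applies, since (iii) and \eqref{fourth} both make $\phi_j^2$ uniformly integrable. It is enough to show that $c_0=1$. Indeed then $c_n=0$ for $n\geq1$, so $\sigma$ is normalised arc length, and by Theorem \ref{thm:class} almost every component is Berry's random wave.

Under (ii) we already know that $c_0=1$. Under (iii) or \eqref{fourth} we have $\E c_0=1$ and $\E[u(0)^4]\leq3$. Put $A=\sum_\xi\sigma(\{\xi\})^2$. In a component of the form \eqref{form}, counting antipodal pairs shows that the fourth moment is $3c_0^2-3A$. By Wiener's lemma the Ces\`aro means of $|c_n|^2$ tend to $2A$. Lemma \ref{lem:ladder} and Fatou's lemma give $2\E A\leq\Var(c_0)$. Therefore
$$3\geq\E[u(0)^4]=3+3\Var(c_0)-3\E A\geq3+\tfrac32\Var(c_0),$$
and $c_0=1$.
\end{proof}

\section{Symmetries of a non-Gaussian wave}\label{sec:sym}

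We now begin the proof of Theorem \ref{thm:class}. It is enough to prove the following.

\begin{thm}\label{thm:W}
In an ergodic system every real element of $W$ is a centred Gaussian variable.
\end{thm}

Indeed, split $u(0)$ into its pure point part and its part in $W$. Eigenfunctions of an ergodic action have constant modulus, so the first part gives the sum in \eqref{form}. By Theorem \ref{thm:W} the second gives a Gaussian field $u_c$. A Gaussian field whose spectral measure has no atoms is weakly mixing, and so it is independent of any factor with pure point spectrum.

From here on we suppose that Theorem \ref{thm:W} is false. A \emph{copy} of a finite family $v$ in $W$ is a family, in any system, whose translates have the same joint law as those of $v$. We write $\langle z,v\rangle$ in \eqref{rigid} for the matrix of inner products of the members of two families. In Lemma \ref{lem:rigid} we construct a non-zero finite family $v$ and constants $\delta,C>0$ with the following property. For any three copies $v,v',v''$ in an ergodic system,
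\begin{equation}\label{rigid}
\norm{v'-v},\norm{v''-v}\leq\delta\quad\Longrightarrow\quad\norm{v'-v''}\leq C|\langle v'-v'',v\rangle|.
\end{equation}

Let $X$ be the system generated by $v$. Let $G$ be the group of its automorphisms that commute with translations, with the strong operator topology. We write $(gf)(\omega)=f(\omega\cdot g)$. A \emph{joining} is a translation invariant measure on a power of $X$ whose marginals are all $\mu$. The \emph{graph} of $g\in G$ is the law of $(\omega,\omega\cdot g)$.

\begin{prop}\label{prop:lie}
\leavevmode
\begin{enumerate}[(a)]
\item An ergodic joining with $\norm{v(\omega')-v(\omega)}\leq\delta$ is the graph of an element of $G$.
\item The set $U=\{g:\norm{gv-v}\leq\delta\}$ is compact, and $G$ is a Lie group.
\item There is an $R_0$ such that $T_x\notin U$ for $|x|\geq R_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take two copies $\omega',\omega''$ of the second coordinate that are conditionally independent given $\omega$. In almost every ergodic component, both $(\omega,\omega')$ and $(\omega,\omega'')$ have the law of the given joining. So $\langle v'-v'',v\rangle=0$, and $v'=v''$ by \eqref{rigid}. Hence $\omega'$ is a function of $\omega$. By symmetry this function is invertible, which proves (a).

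Since $v$ generates the system, a sequence $g_n$ converges in $G$ as soon as $g_nv$ and $g_n^{-1}v$ converge. The set $U$ is symmetric, and $Uv$ is totally bounded by \eqref{rigid}. So $U$ is a compact neighbourhood of the identity. Let $K$ be a closed subgroup on which $\norm{kv-v}\leq\delta'\leq\delta$, and put $z=kv-v$ for some $k\in K$. The average of $k'z$ over $k'\in K$ is zero, so
$$|\langle z,v\rangle|=\left|\int_K\langle z,v-k'^{-1}v\rangle\,dk'\right|\leq C\delta'\norm z.$$
For small $\delta'$, \eqref{rigid} forces $z=0$. A locally compact group with no small subgroups is a Lie group \cite{MZ55}. This proves (b).

The closure of the translations in $G$ is a connected abelian Lie group, hence a product of some $\R^a$ and a torus. No one-parameter group of translations lies in the torus, because its spectrum on $W$ has no atoms. So the projection $\R^2\to\R^a$ is an injective linear map, and (c) follows.
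\end{proof}

We next enlarge the translations to an abelian group of symmetries that admits very few deformations. The construction is a form of prolongation for an overdetermined system.

Let $\fg$ be the Lie algebra of $G$ and let $\ft\cong\R^2$ be the central subalgebra of translations. The group $G$ acts faithfully on $W$. For $c\in\fg$ write $e^{is\hat c}$ for the action of $\exp(sc)$. We regard $\hat c$ as an operator on the smooth vectors of $W$.

Let $\fb\supset\ft$ be an abelian subalgebra with basis $b_1,\dots,b_d$. Its joint spectrum on $W$ is described by a finite measure $\nu$ on $\fb^*$ of maximal spectral type. We write $m(D)$ for the operator associated with a function $m$ on $\fb^*$. Elements of $\fb$ are linear functions on $\fb^*$, and $\hat b=b(D)$. Let $I(\fb)$ be the ideal of real polynomials that vanish $\nu$-almost everywhere, and let $\cV\subset\fb^*$ be its zero set. Let $Z=\xi_1+i\xi_2\in\ft\otimes\mathbb C$. Then $|Z|=1$ on $\cV$, and every level set of $Z$ is $\nu$-null.

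A \emph{derivation} of $\fb$ is a linear map $\vartheta$ from $\fb$ to its centraliser in $\fg$ such that
\begin{equation}\label{der}
\sum_i(\partial_i\Phi)(D)\,\widehat{\vartheta b_i}=0\qquad\text{for all }\Phi\in I(\fb).
\end{equation}
It suffices to check this on generators of $I(\fb)$. An \emph{$r$-derivation} is an $r$-linear map that is a derivation in each variable. If a derivation $\vartheta$ takes values in $\fb$, then $e^{s\vartheta}$, acting on polynomials, preserves $I(\fb)$.

\begin{lemma}\label{lem:rot}
Let $\vartheta$ be a derivation with values in $\fb$. On each irreducible component of $\cV$ we have $e^{s\vartheta}Z=e^{i\alpha s}Z$ for a real constant $\alpha$.
\end{lemma}

\begin{proof}
For $\zeta\in\cV$, the exponential polynomial $s\mapsto(e^{s\vartheta}Z)(\zeta)$ has modulus one on $\R$. Being bounded, it is a trigonometric sum. Its largest and smallest frequencies agree, since otherwise their difference would appear in its modulus squared. So it equals $e^{i\alpha s}Z(\zeta)$, where $i\alpha$ is an eigenvalue of $\vartheta$. The finitely many algebraic sets $\{\vartheta Z=i\alpha Z\}$ cover $\cV$, so each component lies in one of them.
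\end{proof}

\begin{prop}\label{prop:alg}
There is an abelian subalgebra $\fb\supset\ft$, invariant under $\Ad(G)$, with the following properties.
\begin{enumerate}[(a)]
\item For each non-zero $k\in\fb^*$, the set of $\zeta$ with $\langle\nabla\Phi(\zeta),k\rangle=0$ for all $\Phi\in I(\fb)$ is $\nu$-null.
\item Every derivation takes values in $\fb$, and every $2$-derivation is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S$ be an $r$-derivation of $\ft$, extended by complex linearity, and let $a$ be the operator of $S(Z,\dots,Z)$. Apply \eqref{der} to $\Phi=Z\overline Z-1$. We find that replacing $j$ of the arguments by $\overline Z$ changes $a$ to
\begin{equation}\label{powers}
(-Z(D)^{-2})^ja.
\end{equation}
If $S\neq0$ then $a\neq0$. These $r+1$ operators are then linearly independent, because $Z(D)$ has no eigenvalues. So $r<\dim\fg$.

Put $\fb_0=\ft$. Given $\fb_l$, let $r_l$ be the largest $r$ for which it has a non-zero $r$-derivation. Let $\fe_l$ be the span of the values of all $r_l$-derivations, and put $\fb_{l+1}=\fb_l+\fe_l$. If there are no non-zero derivations we stop. We show by induction that $\fb_l$ is abelian and invariant, that it satisfies (a), and that
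\begin{equation}\label{restrict}
\text{for $r\geq2$, an $r$-derivation of $\fb_l$ that vanishes on $\ft^r$ is zero.}
\end{equation}
By the first paragraph, \eqref{restrict} ensures that $r_l$ is finite. All these statements hold for $\ft$. Invariance passes to $\fb_{l+1}$ because $\Ad(G)$ preserves $I(\fb_l)$.

The commutator of two $r_l$-derivations, in separate variables, is a $2r_l$-derivation. So it is zero, and $\fb_{l+1}$ is abelian.

Let $\vartheta:\fb_l\to\fe_l$ be obtained by fixing all but one variable of an $r_l$-derivation. For $\Phi\in I(\fb_l)$, \eqref{der} says that
\begin{equation}\label{newrel}
\Psi=\sum_i\partial_i\Phi\cdot\vartheta b_i\in I(\fb_{l+1}).
\end{equation}
Suppose that (a) fails for $k\in\fb_{l+1}^*$. By (a) for $\fb_l$, $k$ vanishes on $\fb_l$. Then $\langle\nabla\Psi,k\rangle=\langle\nabla\Phi,k\circ\vartheta\rangle$, so (a) for $\fb_l$ also gives $k\circ\vartheta=0$. Hence $k=0$.

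Let $S$ be a non-zero $r$-derivation of $\fb_{l+1}$ with $r\geq2$. Choose arguments from $\fb_l\cup\fe_l$ on which $S$ does not vanish, with the number $m$ of arguments from $\fe_l$ as small as possible. Suppose that $m\geq1$. Substituting suitable $r_l$-derivations in those $m$ places gives a non-zero multilinear map on $\fb_l$ with
$$mr_l+r-m>r_l$$
variables. It is clearly a derivation in the $r-m$ original variables. For a substituted variable, apply \eqref{der} to \eqref{newrel} in the corresponding place of $S$. The terms in which the derivative falls on $\partial_i\Phi$ have an element of $\fb_l$ in that place, so they vanish by the minimality of $m$. The remaining terms are \eqref{der} for the substituted variable. This contradicts the definition of $r_l$. So $m=0$, and \eqref{restrict} holds for $\fb_{l+1}$.

The process ends at some $\fb=\fb_l$ with $\fe_l\subset\fb$. Suppose that $r_l\geq2$ and let $S$ be a non-zero $r_l$-derivation. By \eqref{restrict} and \eqref{powers}, the linear function $a=S(Z,\dots,Z)$ is non-zero on a set of positive measure. By Lemma \ref{lem:rot} and linearity, $S(Z,t_2,\dots,t_{r_l})/Z$ takes finitely many values on $\cV$ for any $t_i\in\ft\otimes\mathbb C$. By \eqref{powers}, both $aZ^{-1}$ and $aZ^{-3}$ then take finitely many values. So $Z$ takes finitely many values where $a\neq0$, which is impossible. Hence $r_l\leq1$, and (b) holds.
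\end{proof}

Fix this $\fb$. Let $H\subset GL(\fb)$ be the group generated by the $e^\vartheta$, where $\vartheta$ is a derivation. It is connected, so it preserves each irreducible component $\cV_j$ of $\cV$. By Lemma \ref{lem:rot},
\begin{equation}\label{char}
AZ=\chi_j(A)Z\quad\text{on }\cV_j,\qquad|\chi_j(A)|=1,\quad A\in H.
\end{equation}
Let $\ft'$ be the space of those $b\in\fb$ that agree, on each $\cV_j$, with some element of $\ft$. It contains $\ft$, and it is $H$-invariant by \eqref{char}. The projection of $\cV$ to $(\ft')^*$ lies in finitely many ellipses, each of which projects bijectively to $\S^1$. Only finitely many points lie on two distinct ellipses or have a given tangent direction. So $\ft'$ also has property (a) of Proposition \ref{prop:alg}.

\section{Counting patches}\label{sec:count}

In this section we prove Theorem \ref{thm:W}. We show that the realisations of our wave on a box of width $R$ fall into $R^{o(1)}$ classes, and then that this is too few.

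We first choose the functions used to compare realisations. Let $G_\fb$ be the centraliser of $\fb$ in $G$, with Lie algebra $\fz$. It commutes with every $m(D)$. Call $h\in W$ \emph{band-limited} if its spectrum in $\fb^*$ is bounded. Band-limited $G_\fb$-smooth vectors are dense in $W$. Choose a finite family $f$ of them such that
\begin{itemize}
\item linear combinations of its members approximate $v$ to within $\delta/4$,
\item the map $c\mapsto\hat cf$ is injective on $\fz$,
\item no element of $U\cap G_\fb$ other than the identity fixes $f$.
\end{itemize}
The second condition gives the third near the identity, and by compactness finitely many more vectors give it everywhere. Splitting the members, we may assume that each is non-zero and has spectrum in a single $\cV_j$. For $\delta_1>0$ small enough we then have the following.
\begin{enumerate}[({F}1)]
\item In a joining, $\norm{f(\omega')-f(\omega)}\leq\delta_1$ implies $\norm{v(\omega')-v(\omega)}\leq\delta$.
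\item If $g\in G_\fb$ and $\norm{gf-f}\leq\delta_1$, then $g=\exp c$ with $c\in\fz$ and $|c|\leq C\norm{gf-f}$.
\item For every proper subspace $L\subset\fb^*$, $\norm{\one_L(D)f}\norm f<\norm f^2-\delta_1^2$.
\end{enumerate}
Here (F3) follows from the second condition and the compactness of the set of hyperplanes.

We may take $X$ to be a compact metric space on which $G$ acts continuously \cite[Theorem 2.1.19 and Appendix B]{Zim84}. We write $\omega\cdot b$ for $\omega\cdot\exp b$. Identify $\fb$ with $\R^d$ so that $\ft$ and $\ft'$ are coordinate subspaces. For $R\geq t\geq1$, let $\Lambda$ multiply the coordinates in $\ft'$ by $R$ and the others by $t$, and put
$$Q(R,t)=\Lambda[-1,1]^d.$$
A \emph{framed point} is a pair $(\omega,A)\in X\times H$. Its \emph{patch} for $h\in W$ is the function $b\mapsto h(\omega\cdot Ab)$. If $h$ is band-limited then, for almost every $\omega$, these patches are smooth and solve $\Phi(-i\partial_b)F=0$ for all $\Phi\in I(\fb)$. The \emph{distance on $Q$} between two framed points is the distance between their patches for $f$ in $L^2(Q,db/|Q|)$. Since $H$ preserves $\ft'$, the map $\Lambda^{-1}A\Lambda$ is close to the identity whenever $A$ is.

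Let $\cH$ be a countable set of band-limited vectors that is dense in $W$. We require it to be closed under the $\hat b_i$ and under spectral projection to dyadic cubes, and to contain the members of $f$ and of $gf$ for a dense set of $g\in G_\fb$. Fix $\kappa>0$. For each $h\in\cH$ and all integers $L,k\geq1$, choose a continuous function $h'$ close to $h$ in $L^4$. For each $\psi$ in a countable dense subset of $C(X)$ and all $L,k$, choose an average $\psi'$ of $\psi$ over a cube in $\fb$ that is close to $\E\psi$ in $L^1$. We say that $\omega$ is \emph{good} for $Q$ if, for all of these choices,
\begin{equation}\label{good}
\avg_{b\in LQ}|h-h'|^4(\omega\cdot b)\leq\frac1k,\qquad\avg_{b\in LQ}|\psi'-\E\psi|(\omega\cdot b)\leq\frac1k.
\end{equation}
The maximal ergodic inequality holds for any nested family of centred boxes, with a constant depending only on $d$. So we can make the approximations close enough that, for every nested family, the points that are good for all its boxes have measure at least $1-\kappa$.

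Consider boxes $Q_n=Q(R_n,t_n)$ with $t_n\to\infty$ and $t_n/R_n\to\rho\in[0,1]$. Call a sequence $(\omega_n,A_n)$ \emph{admissible} if $\omega_n$ is good for $Q_n$ and $A_n\to1$. Given two or more admissible sequences, push Lebesgue measure on $\R^d$ forward by
$$y\mapsto(y,\ \omega_n\cdot A_n\Lambda_ny,\ \omega_n'\cdot A_n'\Lambda_ny,\ \dots).$$
Along a subsequence these measures converge to a limit $dy\otimes\pi_y$. Since $t_n\to\infty$ and the frames tend to the identity, almost every $\pi_y$ is invariant under $\fb$. The second part of \eqref{good} shows that its marginals are $\mu$. The first part shows that integrals of polynomials of degree at most four in elements of $\cH$ pass to the limit.

In Lemma \ref{lem:limit} we describe these limits for two sequences. There are constants $\epsilon_0$ and $C_0$ such that, if the distances on $Q_n$ are at most $\epsilon_0$, the following hold.
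\begin{enumerate}[({L}1)]
\item For almost every $y\in[-\frac12,\frac12]^d$, $\pi_y$ is the graph of $\exp\gamma(y)$. The function $\gamma$ takes values in $\fz$ and has H\"older norm $\norm\gamma_{C^{1/2}}\leq C_0$.
\item If $\rho=1$, then for almost every $y\in\R^d$, $\pi_y$ is the graph of $g_0\exp(\vartheta y)$. Here $g_0=\exp\gamma(0)$ and $\vartheta$ is a derivation with $|\vartheta|\leq C_0$.
\end{enumerate}

\begin{prop}\label{prop:framed}
Let $0<\epsilon\leq\epsilon_0$ and $\eta>0$. For every large $t$ there are arbitrarily large $R$ with the following property. There is a set of measure at least $1-3\kappa$, consisting of points good for $Q(R,t)$, whose points can be given frames within $C/t$ of the identity and divided into at most $R^\eta$ classes of diameter at most $\epsilon$ on $Q(R,t)$.
\end{prop}

\begin{proof}
We claim that there is an integer $N$, depending on $\epsilon$ but not on $K$, such that the following holds for each $K\geq2$. Consider a class of framed points that are good for $Q(R,t)$ and have diameter at most $\epsilon$ on this box. Suppose that $t$ is large and the frames are close to the identity, both in terms of $K$. Then:
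\begin{enumerate}
\item The class splits into at most $N$ classes of diameter at most $\epsilon$ on $Q(R/2,t/K)$.
\item If $R=t$, we can replace each frame $A$ by some $Ae^{-\vartheta/R}$, with $|\vartheta|\leq C_0$, so that the class splits into at most $N$ classes of diameter at most $\epsilon$ on $Q(KR,KR)$.
\end{enumerate}

For (1), the functions $y\mapsto(\exp\gamma(y))f$ allowed by (L1) form a compact set in the uniform norm. Choose $N$ so that among any $N+1$ of them two are at distance less than $\epsilon/2$. If (1) failed, we would have $N+1$ admissible sequences within $\epsilon$ of each other on $Q(R_n,t_n)$ and at least $\epsilon/2$ apart on $Q(R_n/2,t_n/K)$. Take their joint limit and apply (L1) to the first sequence paired with each of them. This contradicts the choice of $N$.

For (2), choose finitely many $g_i$ in our dense subset of $G_\fb$ so that every $g_0f$ allowed by (L2) is within $\epsilon/4$ of some $g_if$. Increase $N$ so that there are at most $N$ of them. Fix a reference point $(\omega,A)$ in the class. It is enough to show that each member $(\omega',A')$ has a new frame whose patch for $f$ is within $\epsilon/2$, on $Q(KR,KR)$, of the patch of $(\omega,A)$ for some $g_if$. Take a sequence of counterexamples and let $g_0$ and $\vartheta$ be given by (L2). For bounded $y$,
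$$A_n'e^{-\vartheta/R_n}R_ny=A_n'R_ny-\vartheta y+o(1).$$
So with the new frames the limit is the graph of $g_0$ for almost every $y$. This is a contradiction.

Now start with identity frames on $Q(t,t)$. Apart from a set of measure $\kappa$, $X$ splits into a finite number $N_0$ of classes of diameter at most $\epsilon$. Apply (2) $n$ times to reach $Q(K^nt,K^nt)$. The frames move by at most $C\sum_jK^{-j}/t$ in total. Then apply (1) $n$ times to reach $Q(R,t)$ with $R=(K/2)^nt$. The boxes used form two nested families, so the points good for all of them have measure at least $1-2\kappa$. We end with at most $N_0N^{2n}$ classes. If $K$ is chosen with $N^2<(K/2)^\eta$, this is at most $R^\eta$ for large $n$.
\end{proof}

By \eqref{char} a frame acts in the long directions only through rotations. At scale $R$ there are about $R$ distinguishable rotations. We now show that very few of them are used.

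\begin{prop}\label{prop:unframed}
Let $\epsilon>0$ be small and let $\eta>0$. For every large $t$ there are arbitrarily large $R$ with the following property. There is a set of measure at least $1-4\kappa$, consisting of points good for $Q=Q(R,t)$, which splits into at most $R^\eta$ classes that have diameter at most $C_1\epsilon$ on $\frac12Q$ with identity frames. The constant $C_1$ depends only on $d$ and the number of members of $f$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:framed} with a small exponent $\eta'$. Constants in this proof, other than $C_1$, may depend on $t$ and $\epsilon$ but not on $R$. Fix a member $h$ of $f$, with spectrum in $\cV_j$. We assume that $\epsilon\leq\norm h/10$. For large $t$ the patches for $h$ of our framed points have norm between $\norm h/2$ and $2\norm h$ on $Q$.

Let $\mathfrak n$ be the space of $b\in\fb$ that vanish on $\cV_j$. The function $b\mapsto h(\omega\cdot b)$ is invariant under $\mathfrak n$. By \eqref{char}, the restriction of $A$ to $\ft'$ is, modulo $\mathfrak n$, a Lipschitz function of $\chi_j(A)$. The other sides of $Q$ have bounded length. So we can sort the frames into cells on which $A\Lambda$ varies modulo $\mathfrak n$ by at most a small constant $\epsilon'$, with at most $C$ cells for each arc of length $1/R$ of values of $\chi_j(A)$. Choose one frame $A^\flat$ from each cell. By \eqref{good} the gradient of $b\mapsto h(\omega\cdot b)$ has bounded mean square on $2Q$. So, for small $\epsilon'$, replacing $A$ by $A^\flat$ changes the patch for $h$ by at most $\epsilon$.

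Fix a class and let $F$ be the patch for $h$ of one of its members. For each cell define
$$\ell(\omega)=\avg_{b\in Q}h(\omega\cdot A^\flat b)\overline{F(b)},$$
which is an element of $W$. A member of the class whose frame lies in this cell has $|\ell(\omega)|\geq\norm h^2/10$. Write $b=x+s$ with $x\in\ft$ and $s$ in the remaining coordinates. Modulo $\mathfrak n$, $A^\flat$ acts on $\ft$ as the rotation $O$ determined by $\chi_j(A^\flat)$. Hence
$$\norm\ell^2\leq\avg_s\int\Big|\avg_{x\in[-R,R]^2}e^{i\langle Ox,\xi\rangle}\overline{F(x+s)}\Big|^2d\sigma_h(\xi).$$
For fixed $\xi$, any disc of radius $1/R$ contains at most $C$ of the points $O^{-1}\xi$. The large sieve inequality therefore gives $\sum_{\text{cells}}\norm\ell^2\leq C$. By Lemma \ref{lem:wick},
$$\mu\{|\ell|\geq\norm h^2/10\}\leq C\norm\ell^4.$$
Discard these sets for all classes and cells with $\norm\ell^2\leq R^{-2\eta'}$. Their total measure is at most $CR^{\eta'}R^{-2\eta'}$, which tends to zero. Each class now uses at most $CR^{2\eta'}$ cells.

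Do this for every member of $f$ and divide each class according to the cells. For small $\eta'$ this gives at most $R^\eta$ classes. Two points of a new class have patches for $h$ within $3\epsilon$ of each other for the same frame $A^\flat$. Since $A^\flat Q\supset\frac12Q$, a change of variables finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W}]
With so few classes there must be long approximate periods. We will see that these contradict Proposition \ref{prop:lie}(c).

Let $\chi\geq0$ be smooth, with integral one and support in $[-\frac14,\frac14]^2$. For $x\in\ft$ define the empirical autocorrelation
$$\Gamma(\omega,x)=\sum_{h\in f}\avg_s\int_\ft R^{-2}\chi(x'/R)\,h(\omega\cdot(s+x'+x))\overline{h(\omega\cdot(s+x'))}\,dx',$$
where $s$ runs over the cross-section of $\frac12Q$. Its mean is $\sum_h\langle T_xh,h\rangle$. Let $\Gamma_m$ be its average over $m$ independent points $\omega_1,\dots,\omega_m$. We claim that
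\begin{equation}\label{autocorr}
\E\left[\sup_{|x|\leq R}|\Gamma_m(x)-\E\Gamma(x)|\right]\leq\frac{C\norm f^2}{\sqrt m},
\end{equation}
where $C$ depends only on $\chi$. It suffices to treat one $h$ and one $s$. Take a Schwartz function $\psi$, at least one on the unit disc, with Fourier support in the unit disc. The Fourier transform of $\psi(x/R)T_xh$ at $\xi$ is an element of $W$ with spectral measure at most $CR^4\one_{B(\xi,1/R)}\sigma_h$. By \eqref{var}, the Fourier transform of $\psi(x/R)\Gamma_m(x)$ at $\xi$ has standard deviation at most
$$\frac{CR^2}{\sqrt m}\int(1+R|\xi-\xi'|)^{-3}d\sigma_h(\xi').$$
Integrating in $\xi$ gives \eqref{autocorr}.

Choose $m$ so that the right side of \eqref{autocorr} is at most $\delta_1^2/100$. Apply Proposition \ref{prop:unframed} with $\kappa=1/(100m)$ and $\eta=1/(2m)$, and let $X'$ be the resulting set. Consider the points $x\in R_0\mathbb Z^2$ with $|x|\leq\sqrt R$. By Markov's inequality we can choose $\omega_1,\dots,\omega_m\in X'$ so that
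\begin{itemize}
\item the supremum in \eqref{autocorr} is at most $\delta_1^2/10$,
\item for at least half of these $x$, all the points $\omega_i\cdot x$ lie in $X'$.
\end{itemize}
There are at least $cR$ such $x$, and at most $R^{1/2}$ possible $m$-tuples of classes. So there are $x_1\neq x_2$ such that, for every $i$, the points $\omega_i\cdot x_1$ and $\omega_i\cdot x_2$ lie in the same class.

The mean square difference of their patches, with the weight used in $\Gamma$, is at most $C\epsilon^2$. Since the $\omega_i$ are good, translating the weight by $x_1$ or $x_2$ causes an error $O(R^{-1/2})$. Expanding the square gives
$$2\Gamma_m(0)-2\,\mathrm{Re}\,\Gamma_m(x_1-x_2)\leq C\epsilon^2+o(1).$$
Therefore
$$\norm{T_{x_1-x_2}f-f}^2\leq C\epsilon^2+\tfrac25\delta_1^2+o(1)\leq\delta_1^2$$
for small $\epsilon$ and large $R$. By (F1), $T_{x_1-x_2}\in U$. Since $|x_1-x_2|\geq R_0$, this is a contradiction.
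\end{proof}

\section{Technical Lemmata}\label{sec:tech}

It remains to prove \eqref{rigid}, (L1) and (L2). The first lemma uses only Section \ref{sec:wick}. We find a wave that nearly maximises a measure of non-Gaussianity, and perturb it to an exact solution of a closed system of equations whose linearisation is Fredholm.

\begin{lemma}\label{lem:rigid}
If Theorem \ref{thm:W} is false, then some ergodic system contains a non-zero finite family $v$ in $W$ with property \eqref{rigid}.
\end{lemma}

\begin{proof}
In this proof $W$ denotes the real elements. For a suitable phase $\alpha$ the functional
$$J(w)=\E\cos(w+\alpha)-e^{-\norm w^2/2}\cos\alpha$$
has a positive supremum $2\tau$ on $W$. It is bounded, Lipschitz and differentiable. Below, constants depend only on $\tau$, and $\epsilon$ is small in terms of $\tau$. By Ekeland's principle \cite{Eke74} there is a $w_0$ with $J(w_0)\geq\tau$ and $\norm{\nabla J(w_0)}\leq\epsilon$. Put
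$$\beta=e^{-\norm{w_0}^2/2}\cos\alpha,\qquad N(w)=P\sin(w+\alpha)-\beta w,\qquad a_w=\E\cos(w+\alpha)-\beta,$$
and write $K_w$ for the operator $K_V$ with $V=\cos(w+\alpha)$. Then
$$\norm{N(w_0)}\leq\epsilon,\qquad DN(w)=K_w+a_w,\qquad a_{w_0}=J(w_0)\geq\tau.$$
The operator $K_w$ is self-adjoint. By \eqref{HS}, in every ergodic extension,
\begin{equation}\label{Klip}
\norm{K_w}_{HS}\leq\sqrt2,\qquad\norm{K_w-K_{w'}}_{HS}\leq\sqrt2\norm{w-w'}.
\end{equation}

Pass to an ergodic extension $X_1$ in which $\norm{K_{w_0}}_{HS}^2$ is within $\epsilon^2$ of its supremum over all ergodic extensions. In any further ergodic extension, $K_{w_0}$ preserves $W(X_1)$ and has norm at most $\epsilon$ on its orthogonal complement.

At most $32/\tau^2$ eigenvalues of $K_{w_0}$ exceed $\tau/4$ in modulus. So there is a constant $\gamma>0$, depending only on $\tau$, and an interval $[s-2\gamma,s+2\gamma]\subset[\tau/4,\tau/2]$ that contains the modulus of no eigenvalue. For $\norm{w-w_0}\leq\gamma/2$, let $\Pi_w$ be the spectral projection of $K_w$ to the eigenvalues of modulus greater than $s$. By \eqref{Klip} it is a Lipschitz function of $w$. For $z\in\ker\Pi_{w_0}$ in $W(X_1)$ put
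$$\Theta(z)=(1-\Pi_{w_0})(1-\Pi_{w_0+z})N(w_0+z).$$
We have $\norm{\Theta(0)}\leq\epsilon$. On the ball $\norm z\leq\sqrt\epsilon$, the map $\Theta(z)-(K_{w_0}+a_{w_0})z$ has Lipschitz constant $O(\sqrt\epsilon)$. On $\ker\Pi_{w_0}$ the operator $K_{w_0}+a_{w_0}$ has an inverse of norm at most $2/\tau$. The contraction principle gives a zero $z$ of $\Theta$ with $\norm z\leq C\epsilon$.

Put $w=w_0+z$. It is non-zero, since $J(w)>0$. As $\norm{\Pi_w-\Pi_{w_0}}<1$, we have $(1-\Pi_w)N(w)=0$. Let $e_1,\dots,e_n$ be orthonormal eigenvectors spanning the range of $\Pi_w$. Then $n\leq32/\tau^2$, and $v=(w,e_1,\dots,e_n)$ satisfies
\begin{equation}\label{closed}
N(w)=\sum_j\beta_je_j,\qquad K_we_j=\kappa_je_j,
\end{equation}
with constants $|\beta_j|\leq C\epsilon$ and $|\kappa_j|\geq s+\gamma$. Every copy of $v$ satisfies the same equations.

Let $v,v',v''$ be as in \eqref{rigid}. Taking an ergodic joining with $X_1$ that identifies the two copies of $v$, we may assume that the system extends $X_1$. On the orthogonal complement of the $e_j$ we then have $\norm{K_w}\leq\max(s-\gamma,C\epsilon)=s-\gamma$. Write $v'-v''=z=(z_0,\dots,z_n)$. Subtract the equations \eqref{closed} for $v'$ and $v''$ and use \eqref{Klip}. This gives
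$$\norm{(K_w+a_w)z_0}\leq C(\epsilon+\delta)\norm z,\qquad\norm{(K_w-\kappa_j)z_j}\leq C\norm{z_0}+C\delta\norm z.$$
The operators on the left have bounded inverses on the complement of the $e_j$. Using the first inequality and then the second,
$$\norm z\leq C|\langle z,v\rangle|+C(\epsilon+\delta)\norm z.$$
For small $\epsilon$ and $\delta$ this is \eqref{rigid}.
\end{proof}

The second lemma identifies the limits of nearby patches. Step 2 of its proof is a form of velocity averaging \cite{GLPS}.

\begin{lemma}\label{lem:limit}
There are constants $\epsilon_0,C_0>0$, independent of $\rho$, such that (L1) and (L2) hold for the limit of any two admissible sequences whose distances on $Q_n$ are at most $\epsilon_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: conservation laws.} Fix finite sets of generators of $I(\ft')$ and $I(\fb)$. To each generator $\Phi$ associate the polynomial vector
$$V(\zeta,\zeta')=\int_0^1\nabla\Phi(s\zeta+(1-s)\zeta')\,ds\in\fb.$$
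For the generators of $I(\fb)$, multiply the $\ft'$-components of $V$ by $\rho$. Call the resulting vectors $V^1,\dots,V^m$ and write $V^l(\zeta)=V^l(\zeta,\zeta)$. For each $k\neq0$,
\begin{equation}\label{nondeg}
\nu\{\zeta:\langle V^l(\zeta),k\rangle=0\text{ for all }l\}=0.
\end{equation}
This follows from property (a) for $\ft'$ if $k$ is non-zero on $\ft'$, and from property (a) for $\fb$ otherwise.

Let $F$ and $F'$ be the patches of the two sequences for $h,h'\in\cH$. Define $V^l[F,F']$ by replacing each monomial $\zeta^\alpha\zeta'^\beta$ in $V^l$ by $(-i\partial_b)^\alpha F\cdot\overline{(-i\partial_b)^\beta F'}$, and $\rho$ by $t_n/R_n$. Before rescaling we have $\langle V,\zeta-\zeta'\rangle=\Phi(\zeta)-\Phi(\zeta')$. Both patches are annihilated by $\Phi(-i\partial_b)$. So, in the variable $y=\Lambda_n^{-1}b$,
\begin{equation}\label{cons}
\mathrm{div}_yV^l[F,F']=0.
\end{equation}
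For $h,h'\in W$ define a density $M_{h,h'}$ by
$$\int_SM_{h,h'}(y,\zeta)\,d\nu(\zeta)=\int(\one_S(D)h)(\omega)\overline{h'(\omega')}\,d\pi_y.$$
Since $\pi_y$ is $\fb$-invariant, vectors with disjoint spectra are orthogonal under $\pi_y$. Apply \eqref{cons} to the projections of $h$ to dyadic cubes and pass to the limit. For almost every $\zeta$ we obtain, in the sense of distributions,
\begin{equation}\label{transport}
V^l(\zeta)\cdot\nabla_yM_{h,h'}(y,\zeta)=0.
\end{equation}
By density this holds for all $h,h'\in W$.

\emph{Step 2: no oscillation at intermediate scales.} Divide $\fb^*$ into dyadic cubes of side $s$ with centres $\zeta_j$. Let $h_j,h_j'$ be the pieces of $h,h'\in\cH$, and put $m_j=\norm{h_j}^2+\norm{h_j'}^2$. We show that
\begin{equation}\label{novar}
q_s(\omega,\omega')=\sum_jh_j(\omega)\overline{h_j'(\omega')}\qquad\text{satisfies}\qquad\lim_{s\to0}\int\chi(y)^2\,\Var_{\pi_y}(q_s)\,dy=0
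\end{equation}
for any smooth cut-off $\chi$.

Let $F_j,F_j'$ be the patches for $h_j,h_j'$. Put $p_j=F_j\overline{F_j'}$ and write $V^l[F_j,F_j']=V^l(\zeta_j)p_j+r_j^l$. Expand $V^l$ about $(\zeta_j,\zeta_j)$ and use the $L^4$ bound of Lemma \ref{lem:wick}. As $n\to\infty$, the $L^2$ norms of $p_j$ and $r_j^l$ on the support of $\chi$ are at most $Cm_j+o(1)$ and $Csm_j+o(1)$ respectively. By \eqref{cons},
\begin{equation}\label{cutcons}
V^l(\zeta_j)\cdot\nabla(\chi p_j)=-\mathrm{div}(\chi r_j^l)+\nabla\chi\cdot V^l[F_j,F_j'].
\end{equation}
Take Fourier transforms at a frequency $|k|\geq1/s$. Call $j$ \emph{transverse} to $k$ if $|\langle V^l(\zeta_j),k\rangle|\geq\sqrt s|k|$ for some $l$. Dividing \eqref{cutcons} by this symbol, we see that the sum of $\widehat{\chi p_j}(k)$ over the transverse $j$ has norm at most $C\sqrt s+o(1)$ in $L^2(|k|\geq1/s)$.

By \eqref{nondeg} and the compactness of the unit sphere, the sum of $m_j$ over the other $j$ is at most a quantity $\eta(s)$ that is independent of $k$ and tends to zero with $s$. By Cauchy--Schwarz, the square of the sum of $\widehat{\chi p_j}(k)$ over these $j$ is at most $\eta(s)\sum_j|\widehat{\chi p_j}(k)|^2/m_j$. Hence, with $p=\sum_jp_j$,
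$$\limsup_{n\to\infty}\int_{|k|\geq1/s}|\widehat{\chi p}|^2dk\leq C(s+\eta(s)).$$
The functions $\chi p$ have fixed compact support and converge weakly in $L^2$ to $\chi(y)\int q_s\,d\pi_y$. So their Fourier transforms converge in $L^2(|k|\leq1/s)$. Also $\norm{\chi p}^2\to\int\chi^2\int|q_s|^2d\pi_y\,dy$. Together these facts give \eqref{novar}.

\emph{Step 3: a joining near a graph is a graph.} We show that, for almost every $y$ and every $g_0\in G_\fb$,
\begin{equation}\label{dichotomy}
\norm{f(\omega')-g_0f(\omega)}_{L^2(\pi_y)}\leq\delta_1\quad\Longrightarrow\quad\pi_y\text{ is the graph of an element of }G_\fb.
\end{equation}
Decompose $\pi_y$ into components $\pi$ that are ergodic under translations. By \eqref{novar} there is a sequence $s\to0$ such that, for almost every component and all $h,h'\in\cH$,
$$\int q_s\,d\pi\to\int h(\omega)\overline{h'(\omega')}\,d\pi_y.$$
A positive proportion of the components satisfy the hypothesis of \eqref{dichotomy}. By (F1) and Proposition \ref{prop:lie}(a), applied to $(\omega\cdot g_0,\omega')$, such a component is the graph of some $g\in G$.

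Since $\fb$ is $\Ad(G)$-invariant, $g$ moves spectra by a linear map of $\fb^*$. Let $L$ be the fixed space of this map. Then $\sum_j\langle h_j,gh_j'\rangle\to\langle h,g\one_L(D)h'\rangle$ as $s\to0$. So, for all $h,h'\in W$,
$$\int h(\omega)\overline{h'(\omega')}\,d\pi_y=\langle h,g\one_L(D)h'\rangle.$$
Take $h=g_0h'$ and sum over $h'\in f$. This gives $\norm f\norm{\one_L(D)f}\geq\norm f^2-\delta_1^2/2$. By (F3) we have $L=\fb^*$, so $g\in G_\fb$. Now take $h=gh'$. Equality in Cauchy--Schwarz gives $h'(\omega')=h'(\omega\cdot g)$ almost surely under $\pi_y$, for every $h'\in W$. This proves \eqref{dichotomy}.

\emph{Step 4: pointwise smallness.} Let $g_1(y)$ be the identity or, when $\rho=1$, any function $g_0\exp(\vartheta y)$ with $g_0\in G_\fb$ and $\vartheta$ a derivation. Let $e(y,\cdot)$ be the density with respect to $\nu$ of the spectral measure of $f(\omega')-g_1(y)f(\omega)$ under $\pi_y$, summed over the members. Put $E(y)=\int e(y,\zeta)\,d\nu$. By \eqref{der}, $\langle\vartheta V^l(\zeta),\zeta\rangle=0$ on $\cV$. So \eqref{transport} shows that $e(\cdot,\zeta)$ is constant in each of the directions $V^l(\zeta)$.

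There is a function $w\in L^1(\nu)$, of bounded support and depending only on $f$, such that
\begin{equation}\label{dom}
e(y,\zeta)\leq w(\zeta)E(y).
\end{equation}
If $E(y)>\delta_1^2$, this holds because $e$ is at most four times the spectral density of $f$. Otherwise, by \eqref{dichotomy} and (F2), $\pi_y$ is the graph of $g_1(y)\exp c$ with $|c|^2\leq CE(y)$. Then \eqref{dom} follows from $\norm{\one_S(D)(e^{i\hat c}f-f)}\leq\norm{\one_S(D)\hat cf}$.

Now let $g_1$ be the identity. For a small $r>0$, \eqref{dom} and the constancy of $e$ give
$$E(y)\leq\int w(\zeta)\avg_{\tau\in[-r,r]^m}E\Big(y+\sum_l\tau_lV^l(\zeta)\Big)d\nu(\zeta).$$
Iterate this $d$ times. By \eqref{nondeg}, for almost every $(\zeta_1,\dots,\zeta_d)$ the vectors $V^l(\zeta_i)$ span $\R^d$. Where the least singular value of the matrix they form exceeds $a>0$, the iterated average has a density bounded in terms of $a$. The remaining tuples have a total weight that tends to zero with $a$, uniformly in $\rho\in[0,1]$ by Dini's theorem. Since $E\leq4\norm f^2$, for almost every $y\in[-\frac34,\frac34]^d$ we get
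$$E(y)\leq C_a\int_{[-1,1]^d}E+o_a(1)\leq2^dC_a\epsilon_0^2+o_a(1).$$
Choose $a$ and then $\epsilon_0$ small. By \eqref{dichotomy} and (F2), on this cube $\pi_y$ is the graph of $g(y)=\exp\gamma(y)$, where $\norm\gamma_\infty$ is as small as we like.

\emph{Step 5: regularity.} On this cube \eqref{transport} says that, for band-limited $h$,
\begin{equation}\label{system}
\sum_i\partial_{y_i}\left(V_i^l(D)g(y)h\right)=0.
\end{equation}
Take $h=f$ and project onto the finite dimensional span of the vectors $V_i^l(D)\hat cf$, $c\in\fz$. We obtain a finite system
$$\sum_i\partial_{y_i}\left(\mathcal A_i\gamma+\mathcal B_i(\gamma)\right)=0,$$
where the $\mathcal A_i$ are linear and the $\mathcal B_i$ are smooth and vanish to second order at zero. By \eqref{nondeg} and the injectivity of $c\mapsto\hat cf$, the symbol $\sum_ik_i\mathcal A_i$ is injective for $k\neq0$. By compactness this holds uniformly in $\rho$.

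Multiply by a cut-off $\chi$ equal to one on $[-\frac12,\frac12]^d$, and take a finite difference $\Delta_z$. Mikhlin's multiplier theorem gives, with $p=2d$,
$$\norm{\Delta_z(\chi\gamma)}_p\leq C\sum_i\norm{\Delta_z(\chi\mathcal B_i(\gamma))}_p+C|z|\leq C\norm\gamma_\infty\norm{\Delta_z(\chi\gamma)}_p+C|z|.$$
For small $\norm\gamma_\infty$ the first term on the right can be absorbed. So $\chi\gamma$ is bounded in $W^{1,2d}\subset C^{1/2}$. This proves (L1).

\emph{Step 6: the case $\rho=1$.} On $[-\frac12,\frac12]^d$ define $\vartheta_y(b_i)=g^{-1}\partial_{y_i}g\in\fz$. Apply the chain rule in \eqref{system}, for a dense set of $G_\fb$-smooth $h$. This shows that $\vartheta_y$ is a derivation for almost every $y$. By Proposition \ref{prop:alg}(b) its values lie in $\fb$, so they commute. The Maurer--Cartan equation then reads $\partial_{y_i}\vartheta_y(b_j)=\partial_{y_j}\vartheta_y(b_i)$. After mollification in $y$, the map $(b_i,b_j)\mapsto\partial_{y_i}\vartheta_y(b_j)$ is therefore a $2$-derivation, and so it is zero. Hence $\vartheta_y=\vartheta$ is constant and $g(y)=g_0\exp(\vartheta y)$. The bound on $\vartheta$ follows from Step 5.

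It remains to extend this formula to $\R^d$. Define $e$ and $E$ as in Step 4, with $g_1(y)=g_0\exp(\vartheta y)$. Suppose that $E=0$ on the ball $|y|<r$, as we know for $r=\frac12$. By \eqref{nondeg} there is an $a>0$ such that, for every $y\neq0$, the set
$$S_y=\{\zeta:|V^l(\zeta)\cdot y|<a|y|\text{ for all }l\}\qquad\text{satisfies}\qquad\int_{S_y}w\,d\nu\leq\tfrac12.$$
The $V^l$ are bounded on the support of $w$. So there is a $c>0$, independent of $r$, such that for $|y|<(1+c)r$ and $\zeta\notin S_y$ in this support, one of the lines $y+\R V^l(\zeta)$ meets the ball. Then $e(y,\zeta)=0$ for almost all such pairs, and \eqref{dom} gives $E(y)\leq E(y)/2$. So $E=0$ on the ball of radius $(1+c)r$. Iterating, $E=0$ on $\R^d$, and (L2) follows from \eqref{dichotomy} and (F2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABL} M. Abert, N. Bergeron and E. Le Masson. Eigenfunctions and random waves in the Benjamini--Schramm limit. arXiv:1810.05601.

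\bibitem{BS19} \'A. Backhausz and B. Szegedy. On the almost eigenvectors of random regular graphs. \emph{Ann. Probab.} 47, 2019.

\bibitem{Ber77} M. V. Berry. Regular and irregular semiclassical wavefunctions. \emph{J. Phys. A} 10, 1977.

\bibitem{Bou14} J. Bourgain. On toral eigenfunctions and the random wave model. \emph{Israel J. Math.} 201, 2014.

\bibitem{BW16} J. Buckley and I. Wigman. On the number of nodal domains of toral eigenfunctions. \emph{Ann. Henri Poincar\'e} 17, 2016.

\bibitem{Cor82} A. C\'ordoba. Geometric Fourier analysis. \emph{Ann. Inst. Fourier} 32, 1982.

\bibitem{Eke74} I. Ekeland. On the variational principle. \emph{J. Math. Anal. Appl.} 47, 1974.

\bibitem{FS68} C. Foia\c{s} and \c{S}. Str\u{a}til\u{a}. Ensembles de Kronecker dans la th\'eorie ergodique. \emph{C. R. Acad. Sci. Paris} 267, 1968.

\bibitem{GPS} L. Gass, G. Peccati and M. Stecconi. Scars in random waves and the FGF$(1/2)$ universality class. arXiv:2606.07842.

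\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76, 1988.

\bibitem{GK80} V. Guillemin and D. Kazhdan. Some inverse spectral results for negatively curved 2-manifolds. \emph{Topology} 19, 1980.

\bibitem{Han15} X. Han. Small scale quantum ergodicity in negatively curved manifolds. \emph{Nonlinearity} 28, 2015.

\bibitem{HR92} D. A. Hejhal and B. N. Rackner. On the topography of Maass waveforms for $PSL(2,\mathbb Z)$. \emph{Experiment. Math.} 1, 1992.

\bibitem{HR16} H. Hezari and G. Rivi\`ere. $L^p$ norms, nodal sets, and quantum ergodicity. \emph{Adv. Math.} 290, 2016.

\bibitem{Hum18} P. Humphries. Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms. \emph{Math. Ann.} 371, 2018.

\bibitem{Ing} M. Ingremeau. Local weak limits of Laplace eigenfunctions. arXiv:1712.03431.

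\bibitem{Mar99} J. Marklof. Limit theorems for theta sums. \emph{Duke Math. J.} 97, 1999.

\bibitem{MZ55} D. Montgomery and L. Zippin. \emph{Topological Transformation Groups}. Interscience, 1955.

\bibitem{Par} F. Parreau. On the Foia\c{s} and Stratila theorem. arXiv:2312.07968.

\bibitem{Rat83} M. Ratner. Horocycle flows, joinings and rigidity of products. \emph{Ann. of Math.} 118, 1983.

\bibitem{Tacy} M. Tacy. Filament structure of random waves. arXiv:2105.11086.

\bibitem{Zim84} R. J. Zimmer. \emph{Ergodic Theory and Semisimple Groups}. Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
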